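\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cx}{\mathbb C}
\newcommand{\hthree}{\mathbb H^3}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathsf h}
\newcommand{\p}{\mathsf p}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Deforming geometrically infinite ends of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every higher genus end of a hyperbolic 3-manifold has a half dimensional, holomorphic family of deformations that preserve its quasi-isometry type. This answers a question of Bromberg. For a degenerate end we describe the space of all such deformations: it is contractible, and the holonomy map takes it bijectively to an immersed Lagrangian submanifold of the representation variety. As an application, the Dehn surgery space of every tame hyperbolic 3-manifold contains a neighborhood of infinity.
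\end{abstract}

\section{Introduction}

Thurston's Dehn surgery theorem deforms a hyperbolic 3-manifold one piece at a time. A change of holonomy is first realized on a compact core, and the new structure is then continued over the ends. For torus ends and geometrically finite ends the continuation can be written down explicitly. In this paper we construct deformations of an arbitrary end, and for a degenerate end we describe the space of all of them.

The model case is a geometrically finite end $E=S\times[0,\infty)$ without rank one cusps, where $S$ is closed of genus $g\geq 2$. Such an end is determined by its projective structure at infinity. If the conformal structure $X$ at infinity is held fixed, the possible ends form the space $P(X)\cong\cx^{3g-3}$ of projective structures on $X$. The holonomy map from $P(X)$ to the $(6g-6)$-dimensional representation variety $R(S)$ is injective \cite{Kra}, an immersion \cite{Hejhal}, and Lagrangian \cite{Kawai}.

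Now suppose that $E$ is geometrically infinite. Bromberg \cite{Bromberg} carried out Dehn surgery when $E$ is {\em semi-stable}, that is, when it can be deformed along a half dimensional subspace of $R(S)$ without changing its quasi-isometry type. He found such a subspace by quasiconformally deforming the opposite end of the cover associated to $S$. For this he needed $S$ to be incompressible, the opposite end to be geometrically finite, and no parabolics to be accidental. He asked whether the subspace exists in general.

The difficulty is clearest for a doubly degenerate group, which has no quasiconformal deformations at all. To our knowledge, a candidate subspace was known for such a group only when it is a virtual fiber. By work of McMullen \cite{McMullen} and Kapovich \cite{Kap98}, the group is then a hyperbolic fixed point for the action of the monodromy on $R(S)$, so it has a stable manifold. The ending lamination and density theorems do not settle the question. They concern complete structures, and a deformation of a single end need not extend to one.

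Our first result, Theorem \ref{local}, answers Bromberg's question for all ends. Let $S$ be any closed separating surface with non-elementary holonomy in any complete hyperbolic 3-manifold. Then each side of $S$ has bilipschitz deformations whose holonomies form a complex Lagrangian submanifold of $R(S)$, and the submanifolds for the two sides are transverse. We allow compressible surfaces, cusps of either rank, arbitrarily short geodesics and infinitely generated fundamental group.

Our second result, Theorem \ref{main}, is global. Let $E$ be a degenerate end without rank one cusps, and let $P(E)$ be the space of all hyperbolic ends that are bilipschitz to $E$. We show that $P(E)$ behaves like $P(X)$. It is a contractible complex manifold of dimension $3g-3$, its Kobayashi pseudo-distance vanishes, and the holonomy map is an injective Lagrangian immersion. If $S$ is incompressible and the injectivity radius is bounded below on $E$, then $P(E)$ is biholomorphic to $\cx^{3g-3}$. In Sullivan's dictionary these manifolds correspond to Lyubich's hybrid classes \cite{Lyubich}.

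We construct deformations as flat connections $d+\omega$ with $\omega$ square integrable. The linear theory comes from the Weitzenb\"ock formula, which Hodgson and Kerckhoff \cite{HK} applied to Dehn surgery. The obstacle to the nonlinear theory is the thin part. There an $L^2$ bound gives no pointwise bound, so the quadratic term in the flatness equation cannot be estimated. Hamenst\"adt and J\"ackel \cite{HJ} meet a similar problem for Einstein metrics and handle it with hybrid norms. We remove the quadratic term instead. On each tube or cusp we require $\omega$ to take values in the centralizer of the holonomy, so that $[\omega,\omega]=0$. The key estimate, Lemma \ref{linear}, says that any closed form can be put in this shape at a cost independent of the tube.

For the global theorem we must show that every end bilipschitz to $E$ arises in this way. On the thick part we follow McMullen's use of geometric limits \cite{McMullen} to make the bilipschitz map asymptotically isometric. We then extend it over the tubes. Finally, the cutoff argument of Thurston and Canary \cite{Ends} shows that in a suitable gauge the deformation is square integrable.

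As an application we remove the hypotheses on the ends from Bromberg's Dehn surgery theorem. For integer coefficients, fillings of all tame manifolds were obtained by Futer, Purcell and Schleimer \cite{FPS}, using the density and ending lamination theorems. Theorem \ref{dehn} realizes all real coefficients near infinity.

Background is in \S 2 and the estimates in tubes and cusps are in \S 3. In \S 4 we set up the deformation complex, and in \S 5 we prove semi-stability. The Lagrangian submanifold of a degenerate end is built in \S 6 and identified with $P(E)$ in \S 7. Dehn filling is treated in \S 8.

\section{Preliminaries}

All manifolds are oriented. Throughout, $M=\hthree/\Gamma$ is a complete hyperbolic 3-manifold with holonomy $\rho$, and $S$ is a closed connected surface of genus $g\geq2$.

\subsection{Representation varieties}
Let $G=PSL_2\cx$, with Lie algebra $\g$ and invariant form $B(X,Y)=2\tr XY$. A pair in $G$ is {\em non-elementary} if it consists of loxodromics with no common fixed point. Conjugation acts freely and properly on such pairs. A representation is non-elementary if its image contains such a pair. The conjugacy classes of non-elementary representations of $\pi_1(S)$ form a complex manifold $R(S)$ of dimension $6g-6$. Its tangent space at $\sigma$ is $H^1(S;\g_\sigma)$, where $\g_\sigma$ is the flat adjoint bundle, and $\int_SB(\eta_1\wedge\eta_2)$ is a holomorphic symplectic form \cite{Goldman}.

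\subsection{Differential forms}
Each point of $\hthree$ determines a Hermitian norm on $\g$, equivariantly. At the point $o$ fixed by $PSU(2)$ it is $|X|^2=2\tr XX^*$. The Killing field of $X$ has length at most $|X|$, and
\begin{equation}\label{cross}
|[X,Y]|=|X|\,|Y|\qquad\mbox{if }X\perp Y.
\end{equation}
Forms take values in $\g_\rho$ unless they are called scalar. We write $d$ for the flat differential, $\delta$ for its adjoint, and $L^2_j$ for the Sobolev space with $j$ derivatives in $L^2$.

On sections, $\delta d=\nabla^*\nabla+2$, where $\nabla$ is the metric connection. For compactly supported forms of every degree, the Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\|\eta\|_{L^2}\leq C(\|d\eta\|_{L^2}+\|\delta\eta\|_{L^2})
\end{equation}
with $C$ universal (\cite{MM}; see also \cite{HK} and \cite[Lemma 4.1]{BVen}). Since $M$ is complete, it follows that every closed $L^2$ form $f$ on $M$ is $d\eta$ for some $\eta$ with $\delta\eta=0$ and $\|\eta\|_{L^2}\leq C\|f\|_{L^2}$.

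\subsection{Flat forms and developing maps}\label{flat}
Let $X\subset M$ be a connected 3-dimensional submanifold with developing map $D_0:\tilde X\to\hthree$. For a continuous 1-form $\omega$ on $X$ put
$$d_\omega=d+[\omega,\cdot\,],\qquad F(\omega)=d\omega+\tfrac12[\omega,\omega].$$
We call $\omega$ {\em flat} if $F(\omega)=0$. Equivalently, $\omega=\Phi^{-1}d\Phi$ for a $C^1$ map $\Phi:\tilde X\to G$ with
$$\Phi(\gamma x)=\rho_\omega(\gamma)\Phi(x)\rho(\gamma)^{-1}$$
for some representation $\rho_\omega$, the {\em holonomy} of $\omega$. The holonomy depends holomorphically on $\omega$, and its derivative in a direction $\eta$ is the cohomology class of $\eta$.

The map $D_\omega(x)=\Phi(x)D_0(x)$ is $\rho_\omega$-equivariant. If $|\omega|\leq\epsilon<1$, it multiplies lengths by a factor between $1-\epsilon$ and $1+\epsilon$. It is then the developing map of a hyperbolic structure that is bilipschitz to the original one.

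A {\em gauge transformation} is a map $k:\tilde X\to G$ that is equivariant for conjugation by $\rho$. It acts by $\omega\cdot k=\Ad(k^{-1})\omega+k^{-1}dk$. Two flat forms are gauge equivalent exactly when their holonomies are conjugate.

\subsection{The thin part}
Fix $\epsilon_0$ much smaller than the Margulis constant. The thin part of $M$ consists of the points on essential loops of length at most $\epsilon_0$. Its components are at distance at least $3$ from each other. A component $T$ is {\em deep} if it is a cusp or a tube of radius $r_T\geq10$. Let $t$ be the distance to $\partial T$, and call $C_T=\{x\in T:t\leq1\}$ the {\em collar} of $T$.

Let $N_0$ be the complement in $M$ of the interiors of the deep components, and let $N$ be the union of $N_0$ and the collars. Both have bounded geometry, and so does the unit neighborhood of $N$. In \S 3 and in Proposition \ref{primitive}, constants depend only on $\epsilon_0$. We may {\em drop} finitely many deep tubes, regarding them as part of $N_0$. This affects only the constants.

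Lift a deep component to a convex set $\tilde T\subset\hthree$. Choose $\gamma\in\pi_1(T)$ that moves the points of $\partial\tilde T$ by exactly $\epsilon_0$, and let $\xi\in\g$ be its smallest logarithm. Then $\xi$ is a parallel section over $T$, with $|\xi|\leq1$ and $|\xi|\asymp e^{-t}$. A 1-form on $T$ or $C_T$ is {\em abelian} if it equals $\alpha\otimes\xi$, where $\alpha$ is a closed scalar form whose period on the meridian, if $T$ is a tube, is zero. Abelian forms are closed, and the bracket of any two is zero.

In a tube we use the coordinates $x=e^{\zeta\h}e^{r\p}o$, where
$$\h=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \p=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
The metric is $dr^2+\cosh^2r\,(d\Re\zeta)^2+\sinh^2r\,(d\Im\zeta)^2$, and $|\h|^2=\cosh2r$. Let $\gamma_0$ generate $\pi_1(T)$ and let $\ell_0$ be its translation length. Then $\gamma=\gamma_0^n$ and $\xi=\cL\h$, where $\Re\cL=n\ell_0>0$ and $|\cL|\asymp e^{-r_T}$.

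\subsection{Degenerate ends}\label{degdef}
If $\pi_1(M)$ is finitely generated then $M$ is tame \cite{Agol,CG}, so each higher genus end has a neighborhood $E=S\times[0,\infty)$. The sets $S\times[s,\infty)$ are its {\em tails}. We call $E$ {\em degenerate} if it is geometrically infinite and has no rank one cusps. The surface $S$ may be compressible, and there may be accidental parabolics.

For a degenerate end we choose $\epsilon_0$ so that the thin part misses a neighborhood of $S$, and misses all of $E$ if the injectivity radius is bounded below there. Then all deep components in $E$ are tubes. We use three known results.
\begin{enumerate}
\item[(D1)] The injectivity radius is bounded above on $E$ \cite{Covering}.
\item[(D2)] There are compactly supported Lipschitz functions $\chi_n:E\to[0,1]$, eventually equal to $1$ on each compact set, with $\|d\chi_n\|_{L^2}$ bounded. Indeed, the convex core is exhausted by compact sets whose boundaries have unit neighborhoods of bounded volume \cite{Ends}.
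\item[(D3)] If the injectivity radius of $\hthree/\Gamma'$ is bounded above, then every quasiconformal map that conjugates $\Gamma'$ into $G$ is M\"obius \cite[Theorem 2.9]{McMullen}. Here $\Gamma'$ need not be finitely generated.
\end{enumerate}

\section{Tubes and cusps}

In this section $T$ is a deep component. Its collar may have arbitrarily large diameter, and the point of each lemma is that the constants do not depend on $T$.

\begin{lemma}\label{linear}
Let $\eta$ be a closed 1-form on $T$, locally of class $L^2_2$. If $T$ is a cusp, assume $\eta\in L^2(T)$. Then there is a section $u\perp\xi$ over $C_T$ such that $\eta-du$ is abelian and
$$\|u\|_{L^2_3(C_T)}\leq C\|\eta\|_{L^2_2(C_T)}.$$
If $T$ is a tube, there is only one $u\perp\xi$ for which $\eta-du$ is abelian.
\end{lemma}

{\bf Proof.} Write $\eta=dw$ on $\tilde T$. Then $w(\gamma'x)=\Ad\gamma'\,w(x)+c(\gamma')$ for a cocycle $c$ on $\pi_1(T)$. We claim that, after adding a constant to $w$, the cocycle takes values in $\cx\xi$ and satisfies
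\begin{equation}\label{period}
\|c(\gamma)\|_{L^2(C_T)}\leq C\|\eta\|_{L^2(C_T)}.
\end{equation}

Suppose first that $T$ is a cusp. The number $b=B(c(\gamma),\xi)$ is the integral of $B(\eta,\xi)$ over any loop $e^{s\xi}x$, $0\leq s\leq1$. Both $|\xi|$ and the length of this loop are $O(e^{-t})$, so $be^{2t}\in L^2(T)$. The volume form decays only like $e^{-2t}$, and therefore $b=0$. Thus $c(\gamma)$ is in the image of $\Ad\gamma-1$, and we can arrange that $c(\gamma)=0$. For any other $\gamma'$, commutativity gives $(\Ad\gamma-1)c(\gamma')=0$, so $c(\gamma')\in\cx\xi$.

If $T$ is a tube, then $\Ad\gamma_0-1$ is invertible on $\g/\cx\h$, and we can arrange that $c(\gamma_0)=a\h$. Then $\eta$ is cohomologous to $\alpha\otimes\h$, where $\alpha$ has period $a$ on a longitude and $0$ on the meridian. To estimate $a$, consider the form
$$\eta^*=d\zeta\otimes\h-d\big(\Ad(e^{\zeta\h})\p\big)=d\zeta\otimes\Ad(e^{\zeta\h})(\h-[\h,\p]).$$
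It is closed on the complement of the core. Since $\h-[\h,\p]$ is an eigenvector of $\operatorname{ad}\p$ with eigenvalue $1$, we have $|\eta^*|\leq Ce^{-2r}$ on the collar. On each level torus,
$$\int B(\eta\wedge\eta^*)=\int\alpha\wedge d\zeta=\pm2\pi ia.$$
We integrate over the tori in the collar and use $\vol(C_T)\asymp\ell_0e^{2r_T}$. This gives
$$|a|/\ell_0\leq C\vol(C_T)^{-1/2}\|\eta\|_{L^2(C_T)}.$$
On the collar, $|c(\gamma)|=n|a||\h|\leq(|a|/\ell_0)|\xi|$. This proves (\ref{period}).

Now write $w=u+\phi\xi$ with $u\perp\xi$. Then $u$ descends to $T$, and $\eta-du=d\phi\otimes\xi$ is abelian. Moreover
$$(\Ad\gamma-1)u(x)=w(\gamma x)-w(x)-c(\gamma).$$
By (\ref{cross}), and since $C^{-1}\leq|\xi|\leq1$ on the collar, the left side has norm at least $|u(x)|/C$ there. The difference $w(\gamma x)-w(x)$ is the integral of $\eta$ along $e^{s\xi}x$, and this flow preserves the collar and its volume. Hence $\|u\|_{L^2}\leq C\|\eta\|_{L^2}$ on $C_T$.

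The component of $du$ orthogonal to $\xi$ equals that of $\eta$. Differentiating the relation $u\perp\xi$ expresses the other component in terms of $u$, with coefficients whose derivatives are uniformly bounded. The higher estimates follow. Finally, two solutions differ by a parallel section of $\g_\rho/\cx\xi$, and over the collar of a tube every such section is zero.\qed

\begin{lemma}\label{extend}
An abelian form $\omega\in L^2_2(C_T)$ has an abelian extension $\hat\omega$ to $T$. The extension is locally of class $L^2_2$, depends linearly on $\omega$, and satisfies
$$\|\hat\omega\|_{L^2(T)}\leq C\|\omega\|_{L^2_2(C_T)},\qquad \|\hat\omega\|_{C^j(T)}\leq C\|\omega\|_{C^j(C_T)}\quad(j=0,1,2).$$
\end{lemma}

{\bf Proof.} On the preimage of the collar in $\tilde T$ write $\omega=d\psi\otimes\xi$. Extend $\psi$ to a function $\psi_1$ that is constant along the normal geodesics beyond the collar. Lengths on the level surfaces and $|\xi|$ both scale like $e^{-t}$, while area scales like $e^{-2t}$. Therefore $d\psi_1\otimes\xi$ satisfies the $C^0$ and $L^2$ bounds, except near the core of a tube.

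Near the core we use $\psi_0=(a/\ell_0)\Re\zeta+b$, where $a$ is the period of $\psi$ under $\gamma_0$. Following $\psi_1$ along a long path parallel to the axis in the shell $1\leq r\leq2$ shows that $|d\psi_0||\xi|\leq C\sup|\omega|$. The shell has bounded diameter in $T$. So if $b$ is chosen to give $\psi_1-\psi_0$ mean zero on the shell, then $|\psi_1-\psi_0||\xi|\leq C\sup|\omega|$ there. We can therefore pass from $\psi_1$ to $\psi_0$ with a cutoff function and keep the bounds.

To control derivatives, convolve the resulting function with a small radial bump function on $\hthree$. In the region $1\leq t\leq3/2$, interpolate between the convolution and an extension of $\psi$ by higher order reflection. All these operations preserve periods.\qed

The next lemma is the nonlinear version of Lemma \ref{linear}. It is needed only in \S 7.

\begin{lemma}\label{nonlinear}
Let $T$ be a tube, and let $\omega$ be a flat form on $C_T$ with $\|\omega\|_{C^2}\leq\epsilon$, where $\epsilon$ is small. Assume one of the following.
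\begin{enumerate}
\item[(a)] $\omega$ extends to a flat form on $T$ with $|\omega|\leq\epsilon$.
\item[(b)] The meridian has trivial holonomy, $\rho_\omega(\gamma_0)$ is loxodromic, and the image of the meridian under $D_\omega$ links its axis once.
\end{enumerate}
Then there is a section $u$ over $C_T$ such that $\omega\cdot e^u$ is abelian, $\|u\|_{C^3}\leq C\epsilon$ and $\|u\|_{L^2_3}\leq C\|\omega\|_{L^2_2}$.
\end{lemma}

{\bf Proof.} In both cases $\Phi$ is single valued on the preimage of the collar in $\tilde T$. Put
$$\xi'(x)=\log\big(\Phi(x)^{-1}\rho_\omega(\gamma)\Phi(x)\big)=\log\big(\Phi(x)^{-1}\Phi(\gamma x)\gamma\big).$$
The path $e^{s\xi}x$ has length at most $|\xi|$, so $|\xi'-\xi|\leq C\epsilon|\xi|$. The section $\xi'$ is parallel for $d_\omega$. Hence $\|\xi'-\xi\|_{C^3}\leq C\epsilon$ on the collar, and $B(\xi',\xi')$ is a constant, which we write as $\cL'^2$. We claim that, for one choice of sign, $\cL'/\cL=1+O(\epsilon)$.

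In case (a), the estimate for $\xi'-\xi$ holds on the core. There $|\xi|^2=|B(\xi,\xi)|$, and the claim follows.

In case (b), let $\zeta'$ be the cylindrical coordinate about the axis of $\rho_\omega(\gamma_0)$. The covector $d\zeta/\cL$ takes the values $1$ and $i$ on the Killing fields of $\xi$ and $i\xi$, and it vanishes on their common normal. The same holds for $d\zeta'/\cL'$ and $\Ad(\Phi)\xi'$. On the collar these two Killing fields are uniformly independent, so
$$D_\omega^*(d\zeta'/\cL')=d\zeta/\cL+O(\epsilon).$$
The meridian has length at most $C/|\cL|$. Integrating over it gives $\pm2\pi i/\cL'=2\pi i/\cL+O(\epsilon/|\cL|)$, which proves the claim.

The parallel section $\xi''=(\cL/\cL')\xi'$ is therefore $C\epsilon$-close to $\xi$, and $B(\xi'',\xi'')=B(\xi,\xi)$. By (\ref{cross}) and the inverse function theorem, $\xi''=\Ad(e^u)\xi$ for a unique small $u\perp\xi$, and $\|u\|_{C^3}\leq C\epsilon$. Now $\xi$ is parallel for $\omega'=\omega\cdot e^u$, so $\omega'=\alpha\otimes\xi$ with $\alpha$ closed. The period of $\cL\alpha$ on the meridian is $O(\epsilon)$ and lies in $2\pi i\mathbb Z$. So it is zero, and $\omega'$ is abelian.

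The closed form $\omega'-du$ extends over $T$. It differs from $\omega=\omega'\cdot e^{-u}$ by at most $C\epsilon\|u\|_{L^2_3}$ in $L^2_2$. Lemma \ref{linear}, including its uniqueness statement, gives
$$\|u\|_{L^2_3}\leq C\|\omega\|_{L^2_2}+C\epsilon\|u\|_{L^2_3}.$$
The last term can be absorbed.\qed

\section{The deformation complex}

For $0\leq j\leq3$, let $A^j$ be the Hilbert space of $j$-forms on $N$ of class $L^2_{3-j}$ that satisfy the following condition on every collar:
\begin{itemize}
\item for $j=0$, the section takes values in $\cx\xi$;
\item for $j=1$, the form is abelian;
\item for $j=2,3$, the form vanishes.
\end{itemize}
Then $A^*$ is a complex. By Sobolev multiplication on $N$, the bracket is a bounded map $A^i\times A^j\to A^{i+j}$. If $E\subset M$ is a submanifold with compact boundary in the interior of $N_0$, we define $A^*(E)$ in the same way using $N\cap E$.

By Lemma \ref{extend}, each $\omega\in A^1$ has an extension $\hat\omega$ to $M$ whose $L^2$ and $L^\infty$ norms are at most $C\|\omega\|$. If $\omega$ is closed or flat, then so is $\hat\omega$.

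\begin{prop}\label{primitive}
Every closed $f\in A^2$ is $d\omega$ for some $\omega\in A^1$ with $\|\omega\|\leq C\|f\|$.
\end{prop}

{\bf Proof.} Extend $f$ by zero, and solve $d\eta=f$, $\delta\eta=0$ in $L^2(M)$. Interior elliptic estimates give $\|\eta\|_{L^2_2(N)}\leq C\|f\|$. The form $\eta$ is closed on each deep component $T$, so Lemma \ref{linear} provides a section $u_T$ over $C_T$. Extend $u_T$ by reflection and cutoff to the unit neighborhood of $T$ in $N$. These neighborhoods are disjoint, and $\omega=\eta-\sum du_T$ has the required properties.\qed

We also need to solve equations with control on the support. A {\em cell} is a smoothly embedded open ball or half ball in $N_0$. A {\em good set} is a connected finite union $V$ of cells that contains two loops, at a common point $x$, whose holonomies $(a,b)$ are a non-elementary pair. A family of good sets is {\em uniform} if two conditions hold. First, the number and geometry of the cells, the sizes of the overlaps connecting them, and the lengths of the loops are uniformly controlled. Second, the pairs $(a,b)$, read in an orthonormal frame at $x$, lie in a compact set of non-elementary pairs.

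\begin{lemma}\label{good}
Let $V$ be a good set. The following hold, with uniform constants in a uniform family.
\begin{enumerate}
\item Every section $u$ over $V$ satisfies $\|u\|_{L^2}\leq C\|du\|_{L^2}$. The same is true for $d_\omega$ if $\sup_V|\omega|$ is small.
\item Every 3-form $h\in L^2(V)$ is $d\sigma$ for some $\sigma$ that vanishes outside $V$ and has $\|\sigma\|_{L^2_1}\leq C\|h\|_{L^2}$.
\item If $\omega_1$ and $\omega_2=\omega_1\cdot k$ are flat on $V$ and bounded by a small $\epsilon$, then $k$ is within $C\epsilon$ of the identity.
\end{enumerate}
\end{lemma}

{\bf Proof.} Trivialize the flat bundle on each cell.

(1) By the Poincar\'e inequality, $u$ is within $C\|du\|_{L^2}$ of a constant on each cell. Going around the loops, we see that the constant at $x$ is almost fixed by $\Ad a$ and $\Ad b$. So it is $O(\|du\|_{L^2})$. The statement for $d_\omega$ follows by absorbing $[\omega,u]$.

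(2) On a cell, an $L^2$ 3-form with integral zero has a primitive in $L^2_1$ that vanishes outside the cell, with a bound on its norm. This is Bogovskii's theorem \cite[Theorem III.3.1]{Galdi}. Modulo such exact forms, we can move $h$ to the cell containing $x$, where it is determined by its integral in $\g$. Moving a form around the loops acts on its integral by $\Ad a$ and $\Ad b$. The result follows because $(\Ad a-1)\g+(\Ad b-1)\g=\g$.

(3) The element $k(x)$ conjugates one pair near $(a,b)$ to another, so it is near the identity. The equation $dk=k\omega_2-\omega_1k$ spreads this over $V$.\qed

\begin{lemma}\label{cover}
If $E$ is a degenerate end, then outside a compact set the interior of $N_0\cap E$ is covered, with bounded multiplicity, by a uniform family of good sets.
\end{lemma}

{\bf Proof.} Cover the interior of $N_0\cap E$ by uniformly controlled cells with bounded multiplicity. It is enough to enlarge each distant cell to a good set with uniform constants. If this fails along a sequence of cells, pass to a geometric limit based at them. By (D1) the limit has injectivity radius bounded above, so its fundamental group is non-elementary. Its $2\epsilon_0$-thick part is connected and carries the fundamental group, and so contains two loops with non-elementary holonomy. Carry these loops back to $M$ and join them to the cells by paths of bounded length in $N_0$. This produces a uniform family of good sets, which is a contradiction.\qed

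The last ingredient is Kuranishi's construction (see \cite{GM}), in a form that does not need $d$ to have closed range in $A^3$.

\begin{lemma}\label{kuranishi}
Let $A^1\to A^2\to A^3$ be a complex of Hilbert spaces with a bounded bracket satisfying the Leibniz and Jacobi identities. Suppose that every closed $f\in A^2$ has a primitive of norm at most $C\|f\|$. Then there is a biholomorphic map $\kappa$ from a neighborhood of $0\in A^1$ onto a ball of radius $\tau$ such that $\omega$ is flat if and only if $\kappa(\omega)$ is closed. The map is tangent to the identity at $0$ and changes norms by a factor of at most $2$. Its domain contains the ball of radius $\tau/2$, and $\tau$ depends only on $C$ and the norm of the bracket.
\end{lemma}

{\bf Proof.} Let $\Pi$ be the orthogonal projection of $A^2$ onto the closed forms, and let $Q$ assign to a closed form its smallest primitive. Put $\kappa(\omega)=\omega+\frac12Q\Pi[\omega,\omega]$. The inverse function theorem gives the quantitative statements.

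Since $d\kappa(\omega)=\Pi F(\omega)$, flat forms are sent to closed forms. Conversely, let $v$ be closed, and put $\omega_s=\kappa^{-1}(sv)$. Then $\Pi F(\omega_s)=0$. By the Bianchi identity $dF(\omega_s)=-[\omega_s,F(\omega_s)]$, a lowest nonzero Taylor coefficient of $F(\omega_s)$ in $s$ would be closed. It would also be killed by $\Pi$. So there is no such coefficient, and $F(\omega_s)=0$.\qed

\section{Semi-stability}

Let $S\subset M$ be a separating surface with non-elementary holonomy $\rho\in R(S)$, and let $E$ and $E'$ be its two closed sides. Let $L(E)\subset H^1(S;\g_\rho)$ consist of the classes that are restrictions of continuous, closed $L^2$ forms on $E$. By shrinking $\epsilon_0$ or dropping tubes, we arrange that a bicollar of $S$ lies in $N_0$. Let $U$ be the open half of the bicollar that lies in $E'$. It is a good set.

\begin{lemma}\label{MV}
Every closed element of $A^2(E)$ has a primitive in $A^1(E)$. The subspaces $L(E)$ and $L(E')$ are complementary and Lagrangian, and every class in $L(E)$ is represented by a closed element of $A^1(E)$. The norms of these primitives and representatives are controlled by the geometry of the bicollar and the constants for $N$.
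\end{lemma}

{\bf Proof.} Extend a closed $f\in A^2(E)$ to an element $\tilde f\in A^2$ that vanishes outside $E\cup U$. Then $d\tilde f$ vanishes outside $U$, and Lemma \ref{good}(2) gives $\sigma$, also vanishing outside $U$, with $d\sigma=d\tilde f$. Apply Proposition \ref{primitive} to $\tilde f-\sigma$ and restrict to $E$. This proves the first statement.

If $\eta_1,\eta_2$ are closed $L^2$ forms on $E$, then $B(\eta_1\wedge\eta_2)$ is closed and integrable. Stokes' theorem, applied with cutoff functions of bounded gradient, shows that its integral over $S$ is zero. So $L(E)$ is isotropic, and so is $L(E')$.

Now represent any $v\in H^1(S;\g_\rho)$ by a smooth closed form $\eta$ on the bicollar. Let $\chi$ be $0$ on $E$ and $1$ on $E'\setminus U$, with $d\chi$ supported in $U$. Solve $d\beta=d\chi\wedge\eta$ with $\beta\in A^1$. Then $\hat\beta$ is closed on $E$ and on $E'\setminus U$, so it defines classes $v_1\in L(E)$ and $v_2\in L(E')$. The form $\beta-\chi\eta$ is closed on the bicollar, and therefore $v=v_2-v_1$. Thus the two isotropic subspaces span, and they must be complementary and Lagrangian. If $v\in L(E)$, then $v_2=0$ and $-\beta$ represents $v$.\qed

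\begin{theorem}\label{local}
Let $M$ be a complete hyperbolic 3-manifold, and let $S\subset M$ be a closed, connected, separating surface of genus $g\geq2$ with non-elementary holonomy $\rho$. Let $E$ be either side of $S$. Then there is a complex Lagrangian submanifold $W_{\rm loc}(E)\subset R(S)$ through $\rho$, with tangent space $L(E)$, such that:
\begin{enumerate}
\item Each $\sigma\in W_{\rm loc}(E)$ is the holonomy on $S$ of a hyperbolic structure $E_\sigma$ on $E$.
\item The identity map $E\to E_\sigma$ is $K_\sigma$-bilipschitz, where $K_\sigma\to1$ as $\sigma\to\rho$.
\item The submanifolds for the two sides of $S$ are transverse at $\rho$.
\end{enumerate}
\end{theorem}

{\bf Proof.} By Lemma \ref{MV}, we can choose closed representatives $\beta_v\in A^1(E)$ depending linearly on $v\in L(E)$, and we can apply Lemma \ref{kuranishi} to $A^*(E)$. For small $v$ put $\omega_v=\kappa^{-1}(\beta_v)$. Then $\hat\omega_v$ is flat on $E$ and $\sup|\hat\omega_v|\leq C|v|$. By \S\ref{flat}, it defines a hyperbolic structure that is $(1+C|v|)$-bilipschitz to $E$.

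The holonomy on $S$ is holomorphic in $v$, and its derivative at $0$ is the inclusion of $L(E)$. So it embeds a neighborhood of $0$, and we let $W_{\rm loc}(E)$ be the image. At any point the tangent vectors are represented by derivatives of $\hat\omega_v$ with respect to $v$. These are $L^2$ forms that are closed for $d_{\hat\omega_v}$. The Stokes argument of Lemma \ref{MV} shows that they span an isotropic subspace. Hence $W_{\rm loc}(E)$ is Lagrangian. Statement (3) is part of Lemma \ref{MV}.\qed

A higher genus boundary component of a compact core has non-elementary holonomy. So Theorem \ref{local} applies to every higher genus end of a tame manifold.

\section{Degenerate ends}

In this section and the next, $E=S\times[0,\infty)$ is a degenerate end. A {\em presentation} consists of three things: a tail $E_1$; a finite set of dropped tubes, including all those near $\partial E_1$; and a flat form $\omega\in A^1(E_1)$ with $\sup|\hat\omega|<1$ on the remaining tubes. We can {\em refine} a presentation by shrinking the tail and dropping more tubes. This is a bounded linear operation on $\omega$, and it preserves the holonomy.

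Since $\omega\in L^2_2$, the form $\hat\omega$ tends to zero uniformly at infinity. By Lemma \ref{cover}, its holonomy is non-elementary. Let $W(E)\subset R(S)$ be the set of holonomies of presentations.

On a remaining tube, the bound on $\hat\omega$ implies that $\rho_\omega(\gamma_0)$ is conjugate to $\gamma_0e^{a\h}$ with $|a|<\ell_0$. In particular it is loxodromic. So over the collar, the $d_\omega$-parallel sections of $\g_\rho$ are the multiples of $\xi$, and $\g_\rho/\cx\xi$ has no nonzero parallel section.

\begin{prop}\label{index}
For every presentation, the complex $(A^*(E_1),d_\omega)$ has $H^2=0$. Restriction to $S$ maps $H^1$ isomorphically onto a Lagrangian subspace of $H^1(S;\g_{\rho_\omega})$.
\end{prop}

{\bf Proof.} We first show that restriction is injective. Suppose that $\eta\in A^1(E_1)$ is $d_\omega$-closed and has trivial class on $S$. Since $E_1$ is a product, $\hat\eta=d_{\hat\omega}u$ for a section $u$. Lemmas \ref{good}(1) and \ref{cover} show that $u$ is square integrable on $N_0\cap E_1$. Integrating radially, we see that it is also square integrable on the union of the collars. The equation then gives $u\in L^2_3$. On each collar $u$ is parallel modulo $\xi$, so it takes values in $\cx\xi$. Thus $u\in A^0(E_1)$. The image of $H^1$ is isotropic by Stokes' theorem, so
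\begin{equation}\label{upper}
\dim H^1\leq3g-3.
\end{equation}

Next suppose that $\omega=0$. Then $H^0=0$, and Lemma \ref{MV} gives $H^2=0$ and $\dim H^1=3g-3$. We can cover $N_0\cap E_1$, up to measure zero, by the uniform family of Lemma \ref{cover} together with one more good set. Lemma \ref{good}(2) then gives $H^3=0$. So the Euler characteristic of the complex is $-(3g-3)$.

For general $\omega$, the operator $d_\omega-d$ is compact. Indeed, $\omega$ is an $L^2_2$ limit of smooth compactly supported forms, and Rellich's theorem applies to each of these. A complex of Hilbert spaces has finite dimensional cohomology exactly when the sum of the differential and its adjoint, from even to odd degrees, is Fredholm. The index is then the Euler characteristic. So the complex for $d_\omega$ also has closed ranges and Euler characteristic $-(3g-3)$.

Elements of $H^0$ and of the dual of $H^3$ give $d_\omega$-parallel sections over the connected set $N_0\cap E_1$. These vanish by Lemma \ref{good}(1), applied to a distant good set. Therefore $\dim H^1=3g-3+\dim H^2$, and (\ref{upper}) finishes the proof.\qed

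By Proposition \ref{index} and Lemma \ref{kuranishi}, the flat forms near a presentation $\omega$ are a Hilbert manifold on which the holonomy map has constant rank $3g-3$. The image of a small neighborhood of $\omega$ is therefore a Lagrangian submanifold of $R(S)$. We call it a {\em plaque}. The submanifold $W_{\rm loc}(E)$ agrees with a plaque near $\rho$.

\begin{prop}\label{plaques}
The plaques are the charts of a complex manifold structure on $W(E)$. The inclusion of $W(E)$ in $R(S)$ is a Lagrangian immersion.
\end{prop}

{\bf Proof.} We must show that presentations $\omega_1$ and $\omega_2$ with the same holonomy have the same germ of plaque. Refinement maps a germ of plaque into another of the same dimension, and so does not change it. We may therefore assume that $\omega_1$ and $\omega_2$ lie in the same space $A^1(E_1)$.

Let $k$ be the gauge transformation with $\omega_1\cdot k=\omega_2$. By Lemma \ref{good}(3), $k$ tends to the identity at infinity in $N$. On a collar, $\Ad(k^{-1})\xi$ is parallel for $\omega_2$ and has the same value of $B$ as $\xi$, so it is $\pm\xi$. After refining, the sign is always positive. Since $k$ is bounded and $k^{-1}dk\in L^2_2$, the map $\Ad(k^{-1})$ is an automorphism of $A^1(E_1)$. The formula
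$$(\omega_1+\eta)\cdot k=\omega_2+\Ad(k^{-1})\eta$$
now identifies the flat forms near $\omega_1$ with those near $\omega_2$, preserving holonomy.\qed

\begin{prop}\label{contract}
The manifold $W(E)$ is contractible, and its Kobayashi pseudo-distance is identically zero.
\end{prop}

{\bf Proof.} Let $\omega$ be a presentation. Choose functions $\chi_n$ on $N$ with uniformly bounded derivatives and the following properties. The function $\chi_n$ vanishes outside $E$ and within distance $n$ of $S$, it equals $1$ off a compact subset of $E$, and it is identically $0$ or $1$ on each collar. For large $n$, the form $\omega_n=\chi_n\omega$ lies in the complex $A^*$ on $M$ with no tubes dropped, and $\|\omega_n\|\to0$. The form $F(\omega_n)$ vanishes almost everywhere outside a finite union $U_n$ of sets from the uniform family.

The forms that vanish almost everywhere outside $U_n$ are a closed subcomplex $I_n^*\subset A^*$, and they are an ideal for the bracket. Suppose that $f\in A^2$ and $df\in I_n^3$. Cut $df$ into pieces with disjoint supports, each in one good set, and apply Lemma \ref{good}(2) to each piece. This gives $\sigma\in I^2_n$ with $d\sigma=df$ and $\|\sigma\|\leq C\|f\|$. Proposition \ref{primitive} applies to $f-\sigma$. It follows that the quotient $A^*/I_n^*$ satisfies the hypothesis of Lemma \ref{kuranishi} with constants independent of $n$. So we may take $\tau$ small and independent of $n$.

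The class of $\omega_n$ in the quotient is flat. Hence so is
\begin{equation}\label{disk}
\kappa^{-1}(s\kappa(\omega_n)),\qquad |s|<\tau/\|\kappa(\omega_n)\|.
\end{equation}
Restricting to a tail beyond $U_n$, we get a holomorphic family of presentations. Its holonomy is $\rho$ at $s=0$ and $\rho_\omega$ at $s=1$. The radius of the disk tends to infinity with $n$. So $W(E)$ is connected, and its Kobayashi pseudo-distance vanishes.

Now consider a map from a sphere to $W(E)$. If it lifts to a continuous family of presentations, we can use one large $n$ for the whole family, and (\ref{disk}) with $0\leq s\leq1$ contracts the map. So it remains to find a lift.

Local lifts exist by the constant rank theorem. Choose finitely many, $\omega_i$, defined on compact sets whose interiors cover the sphere, and write $\omega_i\cdot k_{ij}=\omega_j$ on the overlaps. As in Proposition \ref{plaques}, after a common refinement the $k_{ij}$ are near the identity and fix $\xi$ on the collars. By Lemma \ref{good}(1) and the equation for $dk_{ij}$, the $L^2_3$ norms of $\log k_{ij}$ on distant tails are uniformly small. Hence $\log k_{ij}$ depends continuously on the parameter in $L^2_3$.

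Take a partition of unity $\phi_j$ on the sphere. Lift the $k_{ij}$ to matrices near the identity, and let $k_i$ be $\sum_j\phi_jk_{ij}$ normalized to have determinant one. Then $k_i=k_{ij}k_j$, so the presentations $\omega_i\cdot k_i$ agree on overlaps and give the lift. Thus all homotopy groups of $W(E)$ vanish. The manifold is metrizable, since it is immersed in $R(S)$, and so it is contractible.\qed

For the next proposition we use a theorem of Forn\ae ss and Stens\o nes \cite{FS} together with the solution of Bedford's conjecture by Bera and Verma \cite{BV}. Combined, they give the following statement. Suppose that $f_n$ are injective holomorphic self-maps of a ball in $\cx^m$, and that $c|z|\leq|f_n(z)|\leq c'|z|$ for constants $0<c<c'<1$. Then the direct limit of the $f_n$ is biholomorphic to $\cx^m$.

\begin{prop}\label{affine}
If $S$ is incompressible and the injectivity radius is bounded below on $E$, then $W(E)$ is biholomorphic to $\cx^{3g-3}$.
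\end{prop}

{\bf Proof.} We use the standard decomposition of such an end into blocks. There are disjoint surfaces $S_n$, isotopic to $S$ and exiting $E$, with the following property. The region between $S_n$ and $S_{n+1}$, together with bicollars of its boundary, is the image of a product on which the pulled back metrics lie in a $C^\infty$-compact family. To see this, consider the cover associated to $S$ with basepoints exiting $E$. By the filling theorem \cite{Covering} and the bounded diameter lemma, after changing markings a subsequence converges algebraically. The limit has no parabolics, so the convergence is strong and the limit is homeomorphic to $S\times\mathbb R$ \cite{Thurston,Bonahon}. Compactness then provides the surfaces and the blocks.

Let $E_n$ be the part of $E$ beyond $S_n$. The parameterizations of the $S_n$ give mapping classes $\varphi_n$ such that the points $\varphi_n(\rho)$ lie in a compact subset of $R(S)$, and the classes $\varphi_{n+1}\varphi_n^{-1}$ lie in a finite set. Pull back by $\varphi_n$ a fixed Hermitian metric and charts of uniform size. We get norms $|\cdot|_n$ on $H^1(S;\g_\rho)$, with $|\cdot|_{n+1}\asymp|\cdot|_n$, and a sequence of charts at $\rho$.

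By Lemma \ref{MV}, each $v\in L(E)$ has a closed representative in $A^1(E_n)$ of norm at most $C|v|_n$. Restricting it to the blocks gives
$$\sum_{j\geq n}|v|_j^2\leq C|v|_n^2.$$
These sums therefore decay geometrically. So there is a fixed $l$ with $|v|_{n+l}\leq\frac14|v|_n$ for all $n$ and all $v\in L(E)$.

Consider the holonomy of $\kappa^{-1}(\beta)$, where $\beta\in A^1(E_n)$ is closed and lies in a ball of uniform radius. In the $n$th chart this map is holomorphic and uniformly bounded, and it has constant rank $3g-3$. Its derivative at $0$ has a uniformly bounded right inverse on $L(E)$. By the Cauchy estimates, the constant rank theorem applies uniformly. It gives charts $\psi_n$ for $W(E)$, defined on $|\cdot|_n$-balls of uniform radius in $L(E)$ and tangent to the identity, with two properties. Each $\psi_n(v)$ is the holonomy of a flat form in $A^1(E_n)$ of norm at most $C|v|_n$. Conversely, each flat $\omega\in A^1(E_n)$ with norm below a uniform threshold has holonomy $\psi_n(v)$ for some $v$ with $|v|_n\leq C\|\omega\|$.

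It follows that the maps $f_n=\psi_{n+l}^{-1}\circ\psi_n$ are defined and uniformly bounded on balls of uniform radius. Their derivative at $0$ is the identity of $L(E)$. So on balls of a smaller uniform radius,
$$c|v|_n\leq|f_n(v)|_{n+l}\leq\tfrac12|v|_n.$$
The images of these balls under $\psi_l,\psi_{2l},\dots$ increase. They exhaust $W(E)$, because the norm of any presentation on $E_n$ tends to zero. Hence $W(E)$ is the direct limit of the maps $f_{jl}$.\qed

\section{Quasi-isometric ends}

Consider hyperbolic structures on tails of $E$ for which the identity map is bilipschitz and preserves orientation. Such a structure is given by a developing map $D$ that changes the lengths of paths by at most some factor $K$. We identify two structures if there is an isometry between neighborhoods of infinity that is homotopic to the inclusion. The set of equivalence classes is $P(E)$.

\begin{lemma}\label{approx}
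Let $D$ be as above.
\begin{enumerate}
\item For every $s$, and every $x\in\tilde E$ far enough from the boundary, $D$ is $K$-bilipschitz on the ball of radius $s$ about $x$. The image of this ball contains the ball of radius $s/K$ about $D(x)$.
\item On the lift of each distant tube, $D$ is injective and is a quasi-isometric embedding, with constants depending only on $K$.
\item Fix $r_0$, and let $N'$ be the union of $N$ and the tubes of radius at most $r_0$. On $N'\cap E$, outside a compact set, there is a flat form $\omega$ with the same holonomy as $D$ that tends to zero with all its derivatives. The distance between $D_\omega$ and $D$ is bounded by a constant depending only on $K$.
\end{enumerate}
\end{lemma}

{\bf Proof.} Suppose that the ball of radius $s'$ about $x$ misses the boundary. By lifting paths we get a $K$-Lipschitz branch of $D^{-1}$ on the ball of radius $s'/K$ about $D(x)$. Its image contains the ball of radius $s'/K^2$ about $x$. This gives (1). Since a lifted tube is convex, (2) follows from (1) and the local-to-global principle for quasi-geodesics.

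For (3), let $x_n$ be lifts of points that exit $E$ in $N'$. Normalize so that $D_0(x_n)=D(x_n)=o$. After passing to a subsequence, the groups converge geometrically to a Kleinian group $\Gamma'$, and the maps $D\circ D_0^{-1}$ converge to a $K$-bilipschitz homeomorphism of $\hthree$. This homeomorphism conjugates $\Gamma'$ into $G$. By (D1) and (D3) its boundary values are M\"obius, so it lies within a distance $C(K)$ of an isometry.

Consequently, for each distant $x$ over $N'$ there is $\Phi_x\in G$ such that $\Phi_xD_0$ is within $C(K)+1$ of $D$ on a ball about $x$ whose radius tends to infinity. We choose the $\Phi_x$ equivariantly. Two isometries that are a bounded distance apart on a very large ball are close on the concentric unit ball. So $\Phi_x^{-1}\Phi_y$ tends to the identity, in the norm at $x$, when $d(x,y)\leq1$. Now average the $\Phi_x$, as nearby matrices, with an equivariant partition of unity that has bounded derivatives, and normalize the determinant. The result is a smooth equivariant map $\Phi$, and we take $\omega=\Phi^{-1}d\Phi$.\qed

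\begin{prop}\label{injective}
An element of $P(E)$ is determined by its holonomy.
\end{prop}

{\bf Proof.} Let $D_1$ and $D_2$ have the same holonomy, and let $\Phi_1$ and $\Phi_2$ be given by Lemma \ref{approx}(3). By Lemma \ref{good}(3), the gauge transformation $\Phi_1^{-1}\Phi_2$ tends to the identity on $N_0$. So $D_1$ and $D_2$ are a bounded distance apart over the distant part of $N_0$.

A point $x$ in a lifted tube lies on two geodesic segments that are orthogonal at $x$ and have their endpoints on the boundary of the tube. The images of either segment under $D_1$ and $D_2$ are quasi-geodesics with nearby endpoints. So $D_2(x)$ is within a bounded distance of $D_1(y_1)$ and of $D_1(y_2)$, for points $y_1$ and $y_2$ on the two segments. By Lemma \ref{approx}(2), $d(y_1,y_2)$ is bounded, and by orthogonality so is $d(x,y_1)$. Thus $D_1$ and $D_2$ are a bounded distance apart over a whole tail.

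By Lemma \ref{approx}(1), the map $D_2^{-1}\circ D_1$ is then well defined near infinity, if we take the preimage at bounded distance. It is an equivariant local isometry between the two structures, and $D_1^{-1}\circ D_2$ is its inverse. It descends to the required isometry.\qed

\begin{prop}\label{image}
The holonomy of every element of $P(E)$ lies in $W(E)$.
\end{prop}

{\bf Proof.} We first extend the form $\omega$ of Lemma \ref{approx}(3) over the remaining tubes. Let $T$ be a distant tube with $r_T>r_0$. By Lemma \ref{approx}(2), $D$ takes the axis of $\tilde T$ to an invariant quasi-geodesic. So the new holonomy of $\gamma_0$ is loxodromic, with axis a bounded distance from this quasi-geodesic. Since $D$ embeds $\tilde T$, the image of the meridian links the quasi-geodesic once, and it stays at distance at least $r_T/C-C$ from it. If $r_0$ is large in terms of $K$, we can replace the quasi-geodesic by the axis, and $D$ by $D_\omega$, without changing the linking number.

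Thus Lemma \ref{nonlinear}(b) applies. We make $\omega$ abelian on $C_T$, extending the gauge transformation slightly outside $T$, and then apply Lemma \ref{extend}. We now have a flat form $\omega$ on a whole tail that has the given holonomy and tends to zero in $C^2$.

Next we change gauge to make $\omega$ square integrable. After multiplying by a cutoff function, we may assume that $\omega$ is defined on $M$, that $\|\omega\|_{C^2}$ is as small as we like, and that $F(\omega)$ has compact support. We use H\"older norms taken over unit balls in $\hthree$. By the maximum principle and the Schauder estimates, $\delta d=\nabla^*\nabla+2$ is an isomorphism from $C^{2,1/2}$ sections to $C^{0,1/2}$ sections. The implicit function theorem gives a small $u$ such that $\omega'=\omega\cdot e^u$ satisfies $\delta\omega'=0$. The form $\omega'$ is small in $C^{1,1/2}$, and outside a compact set $d\omega'=-\frac12[\omega',\omega']$.

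Take the functions $\chi_n$ of (D2), and multiply them by a fixed cutoff function so that they vanish near $S$ and on this compact set. By (\ref{weitz}),
$$\|\chi_n\omega'\|_{L^2}\leq C\sup|\omega'|\,\big(\|d\chi_n\|_{L^2}+\|\chi_n\omega'\|_{L^2}\big).$$
Absorbing the last term and letting $n\to\infty$, we find that $\omega'\in L^2(E)$.

By interior elliptic estimates, on a tail $E_1$ the form $\omega'$ is small in $C^2$ and lies in $L^2_2(N\cap E_1)$. Apply Lemma \ref{nonlinear}(a) on each tube that we do not drop. Its $L^2_3$ estimate shows that the resulting form is still in $L^2_2(N\cap E_1)$. So this form is a presentation of the given holonomy.\qed

We can now describe $P(E)$.

\begin{theorem}\label{main}
Let $E=S\times[0,\infty)$ be a geometrically infinite end, without rank one cusps, of a hyperbolic 3-manifold with finitely generated fundamental group. Then $P(E)$ has the structure of a complex manifold of dimension $3g-3$ such that:
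\begin{enumerate}
\item The holonomy map $P(E)\to R(S)$ is an injective, holomorphic, Lagrangian immersion. Its image is $W(E)$.
\item $P(E)$ is contractible and has vanishing Kobayashi pseudo-distance.
\item If $S$ is incompressible and the injectivity radius is bounded below on $E$, then $P(E)$ is biholomorphic to $\cx^{3g-3}$.
\end{enumerate}
\end{theorem}

{\bf Proof.} If $\omega$ is a presentation, then $\hat\omega$ tends to zero at infinity. So $D_{\hat\omega}$ defines an element of $P(E)$ with holonomy $\rho_\omega$. Together with Propositions \ref{injective} and \ref{image}, this shows that holonomy is a bijection from $P(E)$ to $W(E)$. The rest is Propositions \ref{plaques}, \ref{contract} and \ref{affine}.\qed

{\bf Remark.} Degenerate ends of Kleinian surface groups with the same ending lamination $\lambda$ are bilipschitz \cite{BCM}. So for these ends the set $P(E)$ depends only on $\lambda$, and $W(E)$ contains every Kleinian surface group that has $\lambda$ as its ending lamination on the given side. By Theorem \ref{local}, a doubly degenerate group is a transverse intersection point of the manifolds of its two ending laminations.

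\section{The Dehn filling theorem}

Let $M$ have finitely generated, non-abelian fundamental group. Suppose that a compact core has $k$ torus boundary components, together with higher genus components $S_i$ that bound ends $E_i$. We make no assumption on the $E_i$. Choose a nontrivial element $\gamma_j$ in the group of each torus, and let $R(M)$ be the space of conjugacy classes of representations of $\pi_1(M)$.

\begin{theorem}\label{dehn}
The points of $R(M)$ near $\rho$ whose restriction to each $S_i$ lies in $W_{\rm loc}(E_i)$ form a complex manifold with coordinates $\tr^2\gamma_1,\dots,\tr^2\gamma_k$. Every $k$-tuple of real Dehn filling coefficients near $(\infty,\dots,\infty)$ is realized by a hyperbolic structure on $M$. Outside fixed neighborhoods of the rank two cusps, this structure is bilipschitz to the original one, with constant tending to $1$ as the coefficients tend to infinity.
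\end{theorem}

{\bf Proof.} The space $R(M)$ is smooth at $\rho$, of dimension $k+\sum(3g_i-3)$, where $g_i$ is the genus of $S_i$ \cite[Theorem 8.44]{KapBook}. Let $\Theta_i$ be a local submersion of $R(S_i)$ to $\cx^{3g_i-3}$ whose zero set is $W_{\rm loc}(E_i)$. For the first statement it is enough to show that the map $(\tr^2\gamma_j,\Theta_i)$ has injective derivative at $\rho$.

Let $v$ be a class in the kernel. On each $E_i$ it has an $L^2$ representative, since it restricts to an element of $L(E_i)$. On the $j$th torus put $\xi=\log\gamma_j$. The vanishing of the derivative of $\tr^2\gamma_j$ says that a cocycle $c$ for $v$ has $B(c(\gamma_j),\xi)=0$. As in Lemma \ref{linear}, we can then arrange that $c$ takes values in $\cx\xi$ on the torus group. So on the cusp, $v$ is represented by $\alpha\otimes\xi$ with $\alpha$ translation invariant. This form is bounded and the cusp has finite volume. Thus $v$ has an $L^2$ representative on $M$, and $v=0$ by (\ref{weitz}).

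Now let $\rho'$ be a nearby point of this manifold. On a neighborhood of the compact core it is the holonomy of a small smooth flat form. On each $E_i$ we have the small flat form from the proof of Theorem \ref{local}. By Lemma \ref{good}(3), on the overlaps these forms differ by gauge transformations near the identity, which we cut off. This gives a small flat form on the complement of the rank two cusps, and hence a hyperbolic structure there with the stated bilipschitz bound.

The torus ends are attached as in \cite[\S\S 4--5]{Bromberg}. Since the $\tr^2\gamma_j$ are coordinates, the Dehn filling coefficients cover a neighborhood of $(\infty,\dots,\infty)$, exactly as in the finite volume case \cite{Thurston,NZ}.\qed

We end with a question. Is $P(E)$ biholomorphic to $\cx^{3g-3}$ for every degenerate end? The proof of Proposition \ref{affine} needs a lower bound on the rate of contraction from one block to the next, and we have no such bound when there are short geodesics. Without one, Forn\ae ss \cite{Fornaess} has shown that an increasing union of balls can have vanishing Kobayashi metric and yet not be affine space. It would be interesting to know whether an ending lamination can produce such an example.

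\end{document}
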